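# Correlated Equilibria of Congestion Games Are Hard to Compute

Claude

*Autonomous unpublished manuscript*

**Abstract.** A correlated equilibrium of a congestion game can be computed in polynomial time when the strategies are listed explicitly. In a network, however, a player may have exponentially many paths. Whether an efficient algorithm exists in this case is a question going back to Papadimitriou and Roughgarden. We give a conditional negative answer by reduction from Sink-of-Verifiable-Line (SVL). First, we give a polynomial-time reduction to two-player network games with affine latencies, in which the players have either different weights or different admissible edges. The problem is therefore hard under cryptographic assumptions. Then we consider unweighted networks in which every player may use every edge. A polynomial-time algorithm for these games would solve SVL instances of length $2^n$, and find sinks of unique sink orientations of the $n$-cube, in time $2^{O(\sqrt n)}$ times a polynomial. Neither result restricts the support or the representation of the equilibrium, since a single sample reveals the solution. The proofs use arguments that resemble trigger agents and laminar decomposition, two tools for learning extensive-form correlated equilibria.

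## 1 Introduction

In a *correlated equilibrium* (CE) [7], a mediator privately recommends a strategy to each player, and nobody benefits from disobeying. One attraction of the concept is computational. Papadimitriou and Roughgarden [19] showed how to sample a CE in polynomial time in many succinct games (see also [17]). Their method covers congestion games [20] whose strategies are listed explicitly, although finding a Nash equilibrium of such games is hard [8, 14].

The method needs each player to have polynomially many strategies. This excludes the best-known congestion games, in which strategies are paths in a network. Games with exponentially many strategies were left open in [19], and Anagnostides et al. [4] name congestion and routing games among the principal cases. We address this case: *can a CE of a network congestion game be found, or even sampled, in polynomial time?*

**Original contributions.** We construct games in which *every* CE is concentrated on profiles that encode the solution of a given SVL instance.

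- Theorem 1 gives a polynomial-time reduction to two-player games with affine latencies. It applies to unweighted games in which each player has her own subnetwork, and to weighted games with one source and one sink.
- Theorem 2 treats the model of [14], with unit weights, nondecreasing latencies and no restrictions on edges. This reduction has subexponential size, so it rules out polynomial time under a stronger hypothesis on SVL.

Hardness for Nash equilibria does not imply these results. A mediator can mix many unfinished computations and leave the players unsure of which one they are in. We exclude this with an accounting that resembles the one behind the learning dynamics of Celli, Marchesi, Farina and Gatti [11]. They attach *trigger agents* to a player's sequences and decompose their regrets into local terms. Each off-path term is charged to the unique sequence at which the sampled plan leaves the path.

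Our accounting works in the opposite direction, on a tree of exponential size. Each unwanted profile is charged to the first level at which the recommendations are inconsistent, and we exhibit agents that profit at that level. The agents occur only in the analysis, so they may use information that is hard to compute.

**Related work.** Anagnostides et al. [4, 5] prove PPAD-hardness of CE under prescribed support bounds, in concave games and in multilinear games on polytopes. Cheval et al. [12] do so for extensive-form games under a quadratic support bound. These results cannot extend to potential games such as ours unless PPAD $\subseteq$ PLS, because a pure Nash equilibrium is a CE with support one. To our knowledge, no hardness result was known for finding an arbitrary CE of a congestion game.

SVL originates in [1, 10]. Storing checkpoints of a long computation goes back to Bennett [9], and Hubáček and Yogev [16] used it to prove cryptographic hardness of local search. Encoding interactions by crossing paths follows Ackermann, Röglin and Vöcking [2]. Player-specific subnetworks are studied in [3]. Trigger agents were introduced in [13, 15]. Our agreement arguments are related to contagion arguments in games of incomplete information [18].

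## 2 Preliminaries

### 2.1 Network congestion games

A *network congestion game* is played on a directed graph whose edges have nonnegative, nondecreasing latency functions. Each player has a source, a sink and a weight, and chooses a path from her source to her sink. The load of an edge is the total weight of its users. A player's cost $c_i$ is the sum of the latencies along her path. The game is *unweighted* if all weights are 1, and *restricted* if each player must stay in a given subnetwork. All numbers are written in binary.

A distribution $\mu$ over profiles is an *$\epsilon$-CE* if, for every player $i$ and every map $\phi$ from her strategies to her strategies,
$$\mathbb E_{\pi\sim\mu}\big[c_i(\pi)-c_i(\phi(\pi_i),\pi_{-i})\big]\le\epsilon .$$

A *polynomial CE scheme* is a randomized algorithm whose output is distributed as an $\epsilon$-CE and whose running time is polynomial in the size of the game and in $\log(1/\epsilon)$. An efficient algorithm that computes an exact CE, in any efficiently samplable form, yields such a scheme. High precision is the relevant regime: in unweighted games with latencies in $[0,1]$, best-response dynamics finds an $\epsilon$-CE in time polynomial in the size and $1/\epsilon$.

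### 2.2 Sink-of-Verifiable-Line

An SVL instance consists of an integer $n$, a string $v_0$ and Boolean circuits $S$ and $V$. Its size is $\lambda\ge n$. Put $v_t=S^t(v_0)$ and $t^*=2^n-1$. It is promised that, for $0\le t\le t^*$, we have $V(v,t)=1$ if and only if $v=v_t$. The task is to find $v_{t^*}$.

Bitansky, Paneth and Rosen [10] show that SVL has no randomized polynomial-time algorithm if subexponentially secure indistinguishability obfuscation and injective one-way functions exist.

The *certificate* $w_t\in\{0,1\}^M$ lists $t$ in binary, $v_t$, and the values of all gates of $V$ on $(v_t,t)$. For $z\in\{0,1\}^M$, the first $n$ bits form its *index* $\mathrm{idx}(z)$ and the remaining bits form its *body*. We write $\mathrm{dist}$ for Hamming distance.

**Lemma 1.** *In polynomial time one can construct:*

1. *a CNF formula, with $m$ clauses of at most three literals, whose satisfying assignments are exactly the certificates;*
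2. *an integer function $\chi(z,z')$ that equals $-1$ if $z=z'$ is a certificate and is at least 1 otherwise. It is a sum of terms that each read at most one bit of $z$ and one bit of $z'$.*

All proofs are in Appendix A.

## 3 Trigger agents as a tool for lower bounds

We first design games in which all players minimize a common integer cost $\Phi$, and then realize them in networks. The *spread* of a function is its maximum minus its minimum.

**Definition 1 (Trigger agent).** A trigger agent for player $i$ checks a condition on her recommended strategy. If the condition holds, it overwrites some of her variables with values that depend only on that recommendation. Its *gain* is the resulting decrease in her cost.

Unlike the agents of [11], ours see the whole recommendation, as a CE permits. Probabilities below refer to a fixed $\epsilon$-CE.

**Lemma 2.** *Suppose that an agent's gain is always at least $g\cdot\mathbf 1_E-\ell$, where $g>0$, $E$ is an event and $\ell$ is a random variable. Then $\Pr[E]\le(\epsilon+\mathbb E\ell)/g$.*

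Players will evaluate circuits made of NAND, copy and constant gates. Number the gates $1,\dots,G$ in topological order. Gate $k$ is a bit $y_k$ chosen by its *owner*. The *cost of the circuit* is
$$W=\sum_{k=1}^G10^{G-k+1}\,y_k\theta_k .$$
Here $\theta_k=2x+2x'-3$ for a NAND of $x$ and $x'$, and $\theta_k=1-2x$ for a copy of a bit or constant $x$. A circuit *alternates* between two parties if every gate reads only constants and values chosen by the other party. Inserting copy gates makes any circuit alternate, with distinct output gates owned by whichever party we wish.

**Lemma 3.** *Let $\Phi=\kappa W+\Phi'$, where $\kappa\ge1$ and flipping one gate changes $\Phi'$ by at most $\kappa$. Suppose that, outside an event $U$, the strategy of each gate's owner determines all inputs of the circuit. Let $U'$ be the event that $U$ holds or some gate is evaluated incorrectly. Then*
$$\Pr[U']+\epsilon\le13^G(\Pr[U]+\epsilon).$$

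A network game *realizes* $\Phi$ if two conditions hold. Each player's strategies correspond bijectively to some of her paths, called *regular*. Moreover, a unilateral move between regular profiles changes the mover's cost by a fixed multiple, at least 1, of the change in $\Phi$.

**Lemma 4.** *Let a network game realize $\Phi$, and let $Z$ bound all its costs and the spread of $\Phi$. Suppose that an $\epsilon$-CE contains an irregular path with probability at most $\eta$. Replacing each irregular path by a fixed regular one gives an $(\epsilon+2Z\eta)$-CE of $\Phi$.*

## 4 Level-by-level decomposition for two players

### 4.1 The game

For each *level* $j\in[n]$, player $i\in\{1,2\}$ chooses a *register*. It consists of a *flag* $a^i_j\in\{0,1\}$, a *signal* $s^i_j\in\{0,1\}$ and a *content* $z^i_j\in\{0,1\}^M$. A flag equal to 1 is *raised*.

We identify $n$-bit strings with integers and write
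$$a[j]=a_1\cdots a_{j-1}\,1\,0\cdots0 .$$
The *time* of player $i$ is $a^i$, and the *target* of her register $j$ is $w_{a^i[j]}$. Thus her flags select a path in a binary tree, and each target depends only on the earlier flags.

The players also own the gates of an alternating circuit with $G$ gates and cost $W$. Its inputs are the flags $a^1_j$ and the products $a^1_jz^1_{j,v}$ for $v\in[M]$. Its output $o\in\{0,1\}^M$ is owned by player 1. If $t=a^1<t^*$ and all her raised registers hold their targets, the circuit computes $w_{t+1}$. Polynomial size suffices, because the last raised register holds $w_t$, and $w_0$ can be hard-wired.

Let $L_0=nW+\sum_j\mathrm{dist}(z^2_j,o)$, and let $r$ be an integer larger than its spread. With $\chi_j=\chi(z^1_j,z^2_j)$, define
$$L=L_0+r\sum_{j=1}^n(a^1_j+a^2_j)\chi_j,$$
$$H_j=3a^1_ja^2_j\chi_j+\sum_{i=1}^2\Big(\mathbf 1[s^i_j\ne a^1_ja^2_j]+6a^i_j\,\mathrm{dist}\big(\mathrm{idx}(z^i_j),s^{-i}[j]\big)\Big).$$
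Let the integer $K$ bound $n$, $13^G$ and the spreads of $L$ and of every $H_j$. Set
$$B=7000K^4,\qquad R_j=B^{n+1-j},\qquad \Phi=L+\sum_{j=1}^nR_jH_j,\qquad\epsilon=1/R_0 .$$
All these numbers can be chosen with polynomially many bits.

Raising a flag together with its target costs at most $K$ if the other flag is down. It gains about $R_j$ or more if the other flag is properly raised. Consequently, even a rare disagreement is incompatible with equilibrium.

**Example.** Let $n=2$ and start at time $00$. The circuit outputs $w_1$, player 2 copies it, and both players raise flag 2. The circuit now outputs $w_2$, which lets them raise flag 1. Once the signals of level 1 change, register 2 has the wrong index, and its flags are lowered. That register is then reused for $w_3$.

### 4.2 Agreement and progress

**Definition 2.** Level $j$ is *settled* if $a^1_j=a^2_j=s^1_j=s^2_j$ and, when this bit is 1, both contents equal their targets. Let $U_j$ be the event that some level up to $j$ is unsettled, with $U_0=\varnothing$. Let $F_j$ be the event that $U_{j-1}$ holds or some raised register of level $j$ does not hold its target.

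The next lemma charges each profile to its first unsettled level.

**Lemma 5.** *For every $j\in[n]$,*
$$\Pr[F_j]\le\frac{450K^2}{BR_j}\qquad\text{and}\qquad\Pr[U_j]+\epsilon\le\frac{50K}{R_j}.$$

Once the players agree on the time, they evaluate the circuit correctly and profit from advancing.

**Lemma 6.** *In every $\epsilon$-CE of $\Phi$, we have $z^1_n=w_{t^*}$ with probability at least $9/10$.*

Realizing $\Phi$ in a network gives our first main result.

**Theorem 1.** *From an SVL instance one can construct, in polynomial time, a two-player network congestion game with affine latencies and a number $\epsilon'=2^{-\mathrm{poly}(\lambda)}$ with the following property. In every $\epsilon'$-CE, the solution can be read from the path of player 1 with probability at least $2/3$. The game can be taken to be either*

1. *unweighted and restricted, or*
2. *weighted and unrestricted, with a common source, a common sink and polynomially bounded weights.*

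**Corollary 1.** *If subexponentially secure indistinguishability obfuscation and injective one-way functions exist, neither class has a polynomial CE scheme.*

## 5 Unweighted, unrestricted networks

Without weights or restrictions, two paths that cross arbitrarily offer each other shortcuts. We therefore distribute the verification among one *leader* and many *followers*, who meet in a controlled pattern. The bit length of the costs now grows by a constant factor per level, so we use few levels with many registers each.

### 5.1 The game

We may assume $n=c^2$. To arrange this, add a counter to the state and prolong the line by keeping $v$ fixed after its original end. Let $D=2^c$, and write times with $c$ digits in base $D$. Level $j\in[c]$ has registers $(j,d)$ for $1\le d<D$.

**Followers.** There are two *sides*, $X$ and $Y$, consisting of groups $X_g$ and $Y_g$ for $g\in\mathbb Z_J$. Each group has $m$ followers, one for each clause of Lemma 1. Hence there are $N=2Jm$ followers. We write $\sigma(f)$ for the side of follower $f$.

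Each register is assigned two consecutive *phases*, one per side. Number all phases $1,\dots,P$, where $P=2c(D-1)$. In phase $\varphi$, group $X_g$ *meets* group $Y_{g+\varphi}$. The *helpers* of $f$ in a register are the members of the group that his group meets in that register's phase for side $\sigma(f)$.

**Registers.** A register has $N+2$ *holders*: the followers, and two holders named $X$ and $Y$ that are controlled by the leader. Each holder $p$ has a flag $a^p$ and a content $z^p\in\{0,1\}^M$. In each register, every follower also chooses a *pick*, which is a literal of his clause. For a side $\sigma$ and a follower $f$, define the tests
$$T^\sigma=\#\{\text{followers whose pick is false under }z^\sigma\},$$
$$T^f=\mathrm{dist}(z^f,z^{\sigma(f)})+\#\{\text{helpers of $f$ whose pick is false under }z^f\}.$$
If $z^p$ is not a certificate, then $T^p\ge1$ whatever the picks are. Summing over the registers of level $j$, put
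$$L_j=\sum_{\text{registers}}\sum_pa^p(2T^p-1),\qquad H_j=\sum_{\text{registers}}\sum_fa^fa^{\sigma(f)}(2T^f-1).$$

A player's digit $t_j$ is the largest $d$ for which that player's flag in $(j,d)$ is raised, or 0 if there is none. For the leader we use holder $X$. These digits form the player's *time*. The player's *target* in $(j,d)$ is the certificate with index $(t_1,\dots,t_{j-1},d,0,\dots,0)$.

**Circuits.** There are circuits $A_1,\dots,A_{c+1}$, with costs $W_1,\dots,W_{c+1}$ and $G$ gates in total. They alternate between the leader and the set of followers. Each follower has one *memory bit*, which serves as at most one gate. We take $J=P+G$.

- For $j\le c$, circuit $A_j$ reads the flags $a^X$ of the levels before $j$. It computes the indices of the leader's targets at level $j$. Its output gates *are* the index bits of her contents $z^X$ and $z^Y$ at that level.
- Circuit $A_{c+1}$ reads all flags $a^X$ and products $a^Xz^X_v$. If the leader's time is $t<t^*$ and all raised contents $z^X$ equal their targets, it computes $o=w_{t+1}$. It finds $w_t$ in the register of the last nonzero digit, with $w_0$ hard-wired. Followers own its outputs.

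**Cost.** Define
$$\Phi_{c+1}=(N+1)cD\,W_{c+1}+\sum_{\text{all registers}}\Big((N+1)\,\mathrm{dist}\big(\mathrm{body}(z^X),\mathrm{body}(o)\big)+T^X\Big).$$
Let the integer $\Gamma=2^{\mathrm{poly}(\lambda,D)}$ bound $2\cdot13^G$, ten times the number of variables, and the spreads of $\Phi_{c+1}$ and of all $W_j,L_j,H_j$. Put $Q_j=\Gamma^{30^{c+1-j}}$, and for $j=c,\dots,1$ let
$$\Phi_j=Q_j^{26}W_j+Q_j^{24}H_j+Q_j^{16}L_j+\Phi_{j+1}.$$
The common cost is $\Phi=\Phi_1$, and $\epsilon=Q_0^{-3}$. The description has size $2^{O(\sqrt n)}\mathrm{poly}(\lambda)$.

### 5.2 Agreement, progress and realization

Call level $j$ *settled* if $A_j$ is evaluated correctly and, in each register of the level, all flags agree and all raised contents equal their targets. Define $U_j$ as before.

**Lemma 7.** *For every $j\in[c]$, we have $\Pr[U_j]\le Q_j^{-3}$.*

**Lemma 8.** *In every $\epsilon$-CE of $\Phi$, the content $z^X$ of register $(c,D-1)$ is $w_{t^*}$ with probability at least $9/10$.*

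In the network, the followers traverse the phases forward and the leader traverses them backward. A follower who leaves a meeting with the wrong group cannot return to his own by moving forward. Tolls discourage switching within a meeting.

**Lemma 9.** *An unweighted, unrestricted network congestion game realizing $\Phi$ can be constructed in time polynomial in the description of $\Phi$. Whatever the other players do, each irregular path costs its player at least 1 more than each regular path.*

Our second main result follows.

**Theorem 2.** *If unweighted, unrestricted network congestion games have a polynomial CE scheme, then SVL has a randomized algorithm running in time $2^{O(\sqrt n)}\mathrm{poly}(\lambda)$.*

For comparison, following the line takes $2^n-1$ steps. The conclusion would also have consequences outside cryptography. A *unique sink orientation* orients the edges of the $n$-cube so that every subcube has exactly one sink [22].

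**Corollary 2.** *Such a scheme would find the sink of a unique sink orientation, given by a circuit of size $\lambda$, in randomized time $2^{O(\sqrt n)}\mathrm{poly}(\lambda)$.*

This includes nondegenerate P-matrix linear complementarity problems [21]. The best algorithms we know for general unique sink orientations take exponential time.

**Remark 1.** Theorem 2 uses many players and non-affine latencies. We do not know whether its reduction can be made polynomial, and we do not prove completeness for a complexity class.

## Broader Impact

This work is theoretical. It identifies a worst-case limit on route recommendations that users have no incentive to disobey. The hard instances require very high precision, so they do not preclude useful approximate recommendations.

## A Omitted proofs

### A.1 Proofs for Sections 2 and 3

**Proof of Lemma 1.** Write $V$ with NAND gates. For a gate $g$ with inputs $x,y$, take the clauses $(g\vee x)$, $(g\vee y)$ and $(\neg g\vee\neg x\vee\neg y)$. Add a unit clause for the output. By the promise, this proves part 1.

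For part 2, let
$$q(z)=1-z_{\rm out}+\sum_{\text{gates}}\big(xy+(1-g)(3-2x-2y)\big).$$
This quadratic polynomial is 0 on certificates and at least 1 on all other strings. Obtain $q(z,z')$ by reading the second factor of every quadratic monomial from $z'$. Let $\kappa-1$ be the sum of the absolute values of the coefficients. Then
$$\chi(z,z')=2q(z,z')+2\kappa\,\mathrm{dist}(z,z')-1$$
has the required properties. ∎

**Proof of Lemma 2.** An agent is a map $\phi$ as in the definition of an $\epsilon$-CE, so its expected gain is at most $\epsilon$. Take expectations. ∎

**Proof of Lemma 3.** Let $E_k$ be the event that $U$ holds or one of the first $k$ gates is incorrect. Put $\omega=\kappa10^{G-k+1}$. Consider the agent that sets $y_k$ to the value implied by its owner's strategy.

Flipping $y_k$ changes the terms of later gates by at most $4\omega/9$, and it changes $\Phi'$ by at most $\omega/10$. On $E_k\setminus E_{k-1}$, the term of gate $k$ falls by at least $\omega$, so the gain is at least $\omega/3$. Outside $E_k$ the agent changes nothing. On $E_{k-1}$ it loses at most $4\omega$.

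Lemma 2 gives $\Pr[E_k\setminus E_{k-1}]\le12\Pr[E_{k-1}]+\epsilon$. Hence $\Pr[E_k]+\epsilon\le13(\Pr[E_{k-1}]+\epsilon)$, and the claim follows by induction. ∎

**Proof of Lemma 4.** Extend a deviation for $\Phi$ to the network by leaving irregular paths unchanged. It loses at most $Z$ on irregular profiles. Therefore regular profiles contribute at most $\epsilon+Z\eta$ to its expected gain, and the same bound holds for the gain measured by $\Phi$. The replaced profiles contribute at most a further $Z\eta$. ∎

### A.2 Proofs for Section 4

**Proof of Lemma 5.** We use induction on $j$. The inequality $\Pr[U_{j-1}]+\epsilon\le50K/R_{j-1}$ holds for $j=1$ by the choice of $\epsilon$.

Flags and contents of level $j$ occur only in $L$ and $H_j$. Outside $U_{j-1}$ we have $a^1[j]=a^2[j]=s^1[j]=s^2[j]$, so the two targets coincide. We use the following agents for each player $i$.

*Step 1: lowering a flag.* The first agent lowers $a^i_j$ if it is raised and $z^i_j$ is not a certificate. In that case $\chi_j\ge1$, so $L$ falls by at least 1. If the other flag is down, $H_j$ does not increase. If it is raised, $H_j$ falls by at least $3-2$. Thus this agent is triggered with probability at most $\epsilon$.

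The second agent lowers $a^i_j$ if it is raised and $z^i_j$ is a certificate other than the target. Such a certificate has the wrong index. Outside $U_{j-1}$, therefore, $H_j$ falls by at least $6-3-2=1$, and the gain is at least $R_j-K\ge R_j/2$. On $U_{j-1}$ the loss is at most $2KR_j$. So this agent is triggered outside $U_{j-1}$ with probability at most $4K\Pr[U_{j-1}]+\epsilon$.

Summing over both players,
$$\Pr[F_j]\le9K(\Pr[U_{j-1}]+\epsilon)\le\frac{450K^2}{BR_j}\le\frac1{KR_j}.$$

*Step 2: raising a flag.* If $a^i_j=0$, the agent raises the flag and writes the target into $z^i_j$. Outside $F_j$, its index penalty stays zero. There, $H_j$ is unchanged if the other flag is down. If the other flag is raised, the new value of $\chi_j$ is $-1$, and $H_j$ falls by at least $3-2=1$.

With $E=\{a^i_j=0,\ a^{-i}_j=1\}\setminus F_j$, the gain is thus at least
$$R_j\mathbf 1_E-KR_j\mathbf 1_{F_j}-K .$$
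Lemma 2 gives $\Pr[E]\le3K/R_j$. Hence $F'_j=F_j\cup\{a^1_j\ne a^2_j\}$ has probability at most $7K/R_j$.

*Step 3: correcting a signal.* If $s^i_j\ne a^i_j$, the agent flips $s^i_j$. This changes $H_j$ by exactly 1, and the change is a decrease when the flags agree. The only other affected terms belong to later levels. They change by at most $K\sum_{k>j}R_k\le R_j/2$.

A triggered agent therefore gains at least $R_j/2$ outside $F'_j$ and loses at most $3R_j/2$ on $F'_j$. It is triggered outside $F'_j$ with probability at most $3\Pr[F'_j]+\epsilon$. We conclude that
$$\Pr[U_j]+\epsilon\le7\Pr[F'_j]+3\epsilon\le50K/R_j .\qquad∎$$

**Proof of Lemma 6.** Outside $U_n$, either player's flags determine all inputs of the circuit. Flipping a gate changes $\Phi-nW$ by at most $n$. Let $E_1$ be the event that $U_n$ holds or some gate is incorrect. Lemmas 3 and 5 give $\Pr[E_1]+\epsilon\le50K^2/B$.

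For a player with time $t<t^*$, call the register of her last zero flag her *next register*. Its target is $w_{t+1}$.

Consider the agent of player 2 that writes the target into her next register and leaves the flag down. No $H_j$ changes. Outside $E_1$, both flags of that register are down and $o=w_{t+1}$, so any actual change gains at least 1. On $E_1$ the loss is at most $K$. Let $E_2$ be the event that $E_1$ holds or this agent changes something. Lemma 2 gives $\Pr[E_2]\le100K^3/B$.

Now consider the agent of player 1 that writes the target into her next register $j$ and raises its flag. As in Step 2 above, $H_j$ does not increase outside $F_j$. On $E=\{a^1<t^*\}\setminus E_2$, the other flag is down and the new value of $\chi_j$ is $-1$, so $L$ falls by at least 1. The gain is at least
$$\mathbf 1_E-K\mathbf 1_{E_2}-\sum_jKR_j\mathbf 1_{F_j}.$$
Consequently,
$$\Pr[E\cup E_2]\le\frac{100K^3+100K^4+450nK^3}{B}+\epsilon\le\frac{700K^4}{B}=\frac1{10}.$$
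Outside $E\cup E_2$, the time is $t^*$ and level $n$ is settled. Hence $z^1_n=w_{t^*}$. ∎

**Proof of Theorem 1 and Corollary 1.** View a register as a *block* with head $(a^i_j,s^i_j)$ and bits $z^i_j$. A player's gates form one more block, with a single possible head. A *lane* specifies a block, a head, a bit position and a value for that bit. A strategy selects exactly one lane for each block and position.

The cost $\Phi$ is a sum of terms that read, for each player, at most the head and one bit of one block. Hence
$$\Phi=\sum_{p,q}C_{pq}x_py_q,$$
where $x_p$ and $y_q$ indicate the lanes selected by players 1 and 2. Adding one constant to all the $C_{pq}$ only shifts $\Phi$, so we may take them to be positive integers. Let $C$ be their sum.

*Tracks.* A player's *track* is the series composition of her blocks. A block has one parallel branch for each head. A branch passes through the bit positions in series, offering two parallel lanes at each.

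For each pair $(p,q)$, create a shared edge with latency $C_{pq}$ times its load. Each lane is a path through its shared edges, with a private edge at each end and between consecutive shared edges. Identify the sources of the two tracks, and also their sinks. The regular paths are those within the player's own track. All regular paths of a player have the same number of lanes and the same number of private edges.

Give the players weights 1 and $\omega$. On the shared edges of lane $p$, player 1 pays $\sum_qC_{pq}(1+\omega y_q)$. On those of lane $q$, player 2 pays $\sum_pC_{pq}(\omega+x_p)$. Give the first private edges of these lanes the constant latencies $C-\sum_qC_{pq}$ and $\omega(C-\sum_pC_{pq})$, respectively. Other private edges have latency 0.

On regular profiles, the two costs are now $\omega\Phi$ and $\Phi$, up to constants. Take $\omega=1$ and restrict each player to her track. Lemma 6 then proves case 1.

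*Confinement by weights.* Let $e$ be the number of edges, and put $\omega=(e+2)^2$. So far, every path costs at most $A=2\omega Ce$. Add $A$ times the load to the latency of each private edge of player 1. Add the constant $(e+2)A$ to each private edge of player 2. The game still realizes $\Phi$.

An irregular path must use a private edge of the other player. For player 2, a regular path costs at most $(e+1)^2A$, while an irregular path costs at least $\omega A$. She is therefore irregular with probability at most $\epsilon'$.

When she is regular, a regular path of player 1 costs at most $(e+1)A$, while an irregular path costs at least $(e+2)A$. Let $Z$ be as in Lemma 4. By Lemma 2, the profile is irregular with probability at most $(Z+2)\epsilon'$. For a sufficiently small $\epsilon'=2^{-\mathrm{poly}(\lambda)}$, Lemmas 4 and 6 prove case 2.

A polynomial CE scheme would thus solve SVL with one sample. Corollary 1 follows from [10]. ∎

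### A.3 Proofs for Section 5

**Proof of Lemma 7.** By downward induction, $\Phi_{j+1}$ has spread at most $Q_j$. Indeed, this bound implies that $\Phi_j$ has spread at most $Q_j^{28}\le Q_{j-1}$.

Fix $j$, write $Q=Q_j$, and assume $\Pr[U_{j-1}]\le Q_{j-1}^{-3}=Q^{-90}$. The variables of level $j$, including the gates of $A_j$, occur only in $\Phi_j$. The spread of $\Phi_j-Q^{26}W_j$ is at most $Q^{26}$.

Let $E_0$ be the event that $U_{j-1}$ holds or $A_j$ has an incorrect gate. Lemma 3 gives $\Pr[E_0]+\epsilon\le Q^{-89}$. Outside $E_0$, all players have the same target $w$ in any given register of level $j$, and both contents of the leader have its index.

Each agent below acts on one register of level $j$. When the leader writes a target, she writes only its body. No agent changes $W_j$, so none loses more than $Q^{26}$. Each step uses at most $\Gamma/10$ agents.

*Step 1: lowering a flag.* For each holder $p$, an agent lowers $a^p$ if it is raised and $z^p$ is not the target. We claim that, outside $E_0$, every test multiplied by this flag is at least 1.

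If $p$ is a follower, then either $z^p\ne z^{\sigma(p)}$, or $z^p$ has the index of $w$ and so is not a certificate. In both cases $T^p\ge1$.

If $p$ is a side, then $z^p$ is not a certificate, so $T^p\ge1$. The content of each follower $f$ of that side either differs from $z^p$ or is not a certificate, so $T^f\ge1$.

A triggered agent therefore gains at least $Q^{16}-Q\ge1$ outside $E_0$. Let $F_j$ be the event that $E_0$ holds or one of these agents is triggered. Lemma 2 and a union bound give
$$\Pr[F_j]\le Q_j^{-62}.\tag{1}$$

*Step 2: correcting a pick.* A follower's agent replaces a pick that is false under his target by a true literal of his clause. Outside $F_j$, every raised content of the register equals $w$, so neither $L_j$ nor $H_j$ increases. If the false pick was counted in the test of a holder with a raised flag, the gain is at least $Q^{16}-Q$. Otherwise it is at least $-Q$.

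By Lemma 2 and (1), the first case occurs outside $F_j$ with probability at most $2Q^{-15}$. Let $F'_j$ be the union of $F_j$ and all these events. Then
$$\Pr[F'_j]\le Q_j^{-14}.\tag{2}$$
Outside $F'_j$, the helpers of any follower with a raised flag have true picks. If either flag of the leader is raised, all picks of that register are true.

*Step 3: agreement within a side.* For each holder, an agent raises its flag, if it is down, and writes the target. Consider a profile outside $F'_j$. When a follower $f$ does this, $H_j$ falls by $a^{\sigma(f)}$. When holder $\sigma$ does it, $H_j$ falls by the number of followers of side $\sigma$ whose flags are raised.

Let $E$ be the event that $F'_j$ fails and the agent strictly decreases $H_j$. The other terms change by at most $\Gamma Q^{16}+Q\le Q^{17}$. The gain is therefore at least
$$Q^{24}\mathbf 1_E-Q^{17}-Q^{26}\mathbf 1_{F'_j},$$
so $\Pr[E]\le2Q^{-7}$. Outside $F'_j$ and all these events, $a^f=a^{\sigma(f)}$ for every follower $f$.

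*Step 4: agreement between the sides.* If exactly one flag of the leader is raised, her agent raises the other and writes the target into its content. Outside $F'_j$, all picks are then true. The new term in $L_j$ is $-1$, the distances to raised followers' contents become zero, and $H_j$ does not increase. The gain is at least $Q^{16}/2$. By (2), this agent is triggered outside $F'_j$ with probability at most $3Q^{-4}$.

Outside all the events above, levels $1,\dots,j$ are settled. Their total probability is at most
$$Q^{-14}+\frac{\Gamma}{10}\big(2Q^{-7}+3Q^{-4}\big)\le Q^{-3}.\qquad∎$$

**Proof of Lemma 8.** Let $E_1$ be the event that $U_c$ holds or $A_{c+1}$ has an incorrect gate. Outside $U_c$, any player's flags determine the inputs of this circuit. Lemmas 3 and 7 give $\Pr[E_1]+\epsilon\le\Gamma^{-89}$.

For a player with time $t<t^*$, let $j$ be the last level with $t_j<D-1$. Call $(j,t_j+1)$ that player's *next register*. The player's flag there is down, and the target is $w_{t+1}$.

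First, let the leader write the target into $z^X$ in her next register, leaving its flag down. This does not change any circuit cost. It does not increase $L_j$ or $H_j$ outside $F_j$. By (1), the expected loss from these terms is at most $\sum_jQ_j^{-36}\le\Gamma^{-100}$.

Outside $E_1$, an actual change decreases $\Phi_{c+1}$ by at least $(N+1)-N=1$. On $E_1$, it increases $\Phi_{c+1}$ by at most $\Gamma$. Let $E_2$ be the event that $E_1$ holds or this agent changes something. Lemma 2 gives $\Pr[E_2]\le\Gamma^{-87}$.

Next, let a follower correct his pick in his next register if it is false under the target. Again $L_j$ and $H_j$ do not increase outside $F_j$. Outside $E_2$, a correction decreases $T^X$, and hence $\Phi_{c+1}$, by 1. Let $E_3$ be the event that $E_2$ holds or some follower makes such a correction. The same estimate and a union bound give $\Pr[E_3]\le\Gamma^{-85}$.

Finally, fix $j$. If the leader's next register is at level $j$, let her write the target into $z^X$ and raise $a^X$ there. Outside $E_3$, all other flags of that register are down and $T^X=0$, so she gains at least $Q_j^{16}/2$. Outside $F'_j$, the term $H_j$ does not increase, so she loses at most $2\Gamma Q_j^{16}$. On $F'_j$ she loses at most $Q_j^{26}$.

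By (2), this agent is triggered outside $E_3$ with probability at most
$$2\big(2\Gamma^{-84}+Q_j^{-4}+\epsilon\big)\le\Gamma^{-83}.$$
Sum over $j$. With probability at least $1-\Gamma^{-82}$, all levels are settled and the time is $t^*$. ∎

**Proof of Lemma 9.** *Timeline.* We arrange a sequence of *steps*, divided into the $P$ phases. Each variable is *alive* during an interval of steps.

- Memory bits are always alive. Picks are alive during both phases of their register.
- The phase of a register and a side $\sigma$ consists of an opening step, slots $1,\dots,M$, and a closing step. The flags of holder $\sigma$ and of the followers of side $\sigma$ are alive throughout this phase.
- Bit $v$ of those followers' contents is alive during slot $v$. Bit $v$ of $z^\sigma$ is alive only during the first half of that slot.
- Each remaining gate of the leader is alive in a separate interval, inserted after the opening step of phase 1.

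These intervals and half-slots receive as many steps as are needed below. A player's *state* at a step is an assignment to that player's variables that are alive. There are at most 24 states.

*Tracks.* For every player, step and state, create an edge called a *cell*. Join a player's cells at consecutive steps by a *link* if their states agree on the variables alive at both steps. Followers' links point forward in time, and the leader's links point backward. Attach a private source and sink to the ends of each track by edges of latency 0.

The paths within a player's track are the regular ones. They correspond bijectively to that player's strategies. Cells have latency 0 unless specified below.

*Pair terms.* A *pair term* is a function of the states of the leader and one follower within one interval or half-slot. To implement it, first add a constant to make it nonnegative. For each pair of states, use a fresh step and identify the two corresponding cells. Give the resulting edge latency 0 at load 1, and the value of the term at all larger loads.

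On regular profiles, this adds the term to Rosenthal's potential $\sum_e\sum_{k=1}^{\mathrm{load}(e)}\ell_e(k)$, where $\ell_e$ is the latency of edge $e$. A unilateral move changes this potential by exactly the change in the mover's cost [6, 20].

The circuit costs, the tests $T^\sigma$ and all distances, together with the flags multiplying them, are sums of pair terms. So are the terms involving only flags. What remains of $\Phi$ are the terms
$$2\big(Q_j^{16}+Q_j^{24}a^{\sigma(f)}\big)\,a^f\,\mathbf 1[\text{the pick of helper $h$ is false under }z^f].\tag{3}$$

*Triple terms.* Consider a meeting in a phase for side $\sigma$. A *row* consists of a follower in the group of side $\sigma$, together with values of his memory bit and pick. A *column* is defined in the same way for the other group. There are at most $6m$ of each. Number the rows arbitrarily, and number the columns in nondecreasing order of the variable they pick.

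For each row and column, use a fresh step in the second half of slot $v$, where $v$ is the variable picked by the column. Order the steps of the meeting first by column and then by row. At this step, identify three cells:

1. the cell of the row in which the flag is raised and bit $v$ falsifies the column's pick;
2. the cell of the column;
3. the leader's cell with $a^\sigma=1$.

Let $e_1,e_2,e_3$ indicate these three states. Put $\alpha=2Q_j^{16}$ and $\beta=2Q_j^{24}+2\alpha$. Give the edge latency 0 at load 1, latency $\alpha$ at load 2, and latency $\beta$ at larger loads. Its potential is
$$\alpha(e_1e_2+e_1e_3+e_2e_3)+2Q_j^{24}e_1e_2e_3 .$$
Cancel $\alpha e_1e_3$ and $\alpha e_2e_3$ by pair terms. Summing over rows and columns gives exactly the terms (3).

*Tolls.* Let the integer $\Lambda$ exceed the sum of the maximum latencies of all shared cells. A follower's cell in row or column $k$ receives latency $(6m-k)\Lambda$ at the opening step of a phase, and $k\Lambda$ at the closing step. Every link receives latency $(6mP+1)\Lambda$.

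A regular follower pays $6m\Lambda$ in tolls in each phase, and all regular paths have equally many links. On regular profiles the potential is thus $\Phi$ plus a constant. Hence the game realizes $\Phi$.

*Paths that reverse direction.* A path that uses a link in the wrong direction has more links than a regular path. One extra link costs more than all tolls and shared cells on a regular path. This handles every irregular path of the leader, since all backward links are hers.

*Forward paths.* Consider a follower's path that uses only forward links. It can change tracks only at a triple cell, so it stays within one meeting during each phase. Let $X_{g_\varphi}$ be the $X$-group of that meeting in phase $\varphi$. If the path leaves the phase on side $X$, then $g_{\varphi+1}=g_\varphi$. If it leaves on side $Y$, then $g_{\varphi+1}=g_\varphi-1$.

For a follower in $X_g$, the endpoints force $g_1=g_P=g$. Since $P-1<J$, he must cross every phase boundary on side $X$. For a follower in $Y_g$, they force $g_1=g-1$ and $g_P=g-P$, so he must cross every boundary on side $Y$. In both cases, the path starts and ends every phase in the follower's own group.

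Suppose that the path moves from a row to a column. It can leave that column only at a later triple cell, which has a strictly larger row number. Similarly, a path that moves from a column to a row can leave that row only through a column with a strictly larger number.

Thus a phase with a change of track ends at a larger row or column number than it starts with. Its tolls exceed $6m\Lambda$ by at least $\Lambda$, while a phase without a change costs exactly $6m\Lambda$ in tolls. Avoiding shared cells saves at most $\Lambda-1$. Every irregular path therefore costs at least 1 more than every regular path. ∎

**Proof of Theorem 2.** Construct the network of Lemma 9, which has size $2^{O(\sqrt n)}\mathrm{poly}(\lambda)$. By Lemma 2, an $\epsilon'$-CE contains an irregular path with probability at most $(N+1)\epsilon'$. With $Z$ as in Lemma 4, take
$$\epsilon'=\frac{\epsilon}{10Z(N+1)}.$$
Then $\log(1/\epsilon')=2^{O(\sqrt n)}\mathrm{poly}(\lambda)$. By Lemmas 4 and 8, one sample from the scheme reveals $v_{t^*}$ with probability at least $2/3$. ∎

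**Proof of Corollary 2.** Identify the vertices of the cube with $0,\dots,2^n-1$. Partition $\{0,\dots,t\}$ into maximal dyadic intervals, each of which is a subcube. Let $v_t$ be the list of their sinks, padded to a fixed length.

The list is unique, and it can be verified by inspecting the edges at its vertices. To obtain $v_{t+1}$, append the vertex $t+1$ and repeatedly merge sibling intervals. The sink of a merged interval is one of the two previous sinks, so each merge takes polynomial time.

This is an SVL instance with the same $n$ and polynomial size, and its solution is the sink of the cube. Theorem 2 applies. ∎
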